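# SPIN GROUPS AND SIGNS OF FOURIER COEFFICIENTS OF HALF-INTEGRAL WEIGHT OVER FUNCTION FIELDS

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

**0.1. Plan of the paper.** The Fourier coefficient of a Hecke eigenform of half-integral weight at a square-free index $D$ is, up to normalization, a square root of a central value $L(1/2,\pi\otimes\chi_D)$. We determine how these square roots are distributed, *signs included*, over the function field of a curve, when the degree of $D$ is fixed and the field of constants grows.

In the first section the coefficients are introduced in the form in which the theta correspondence produces them, namely as sums of a cusp form on $PGL_2$ over class groups. The curve and the conductor of the form are arbitrary. We compute the squares of these sums, and show that the sums themselves are traces of Frobenius on a virtual sheaf over the space of discriminants.

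The second section contains the main result, Theorem 2.2. The limiting law of the normalized coefficient is that of the spin character on a compact group $\mathrm{Spin}(n)$. Different forms, and different additive shifts of $D$, give independent variables. In particular the two signs are equally frequent, all patterns of signs at $D+h_1,\dots,D+h_r$ have the same density, and the signs are independent of the zeros of the $L$-functions.

The Appendix recalls why the sums in question are Fourier coefficients. It is not used in the proofs.

**0.2. On the sign problem.** Over $\mathbf Q$, the relation between coefficients and central values is due to Waldspurger ([Wa1], [Wa2]). The expression of coefficients as sums over classes of binary forms goes back to Shintani, Kohnen, and Katok–Sarnak ([Sh], [Ko], [KaS]). A random matrix model for their size was proposed in [CKRS].

Bruinier and Kohnen [BK] conjectured that the signs are equidistributed, also along fundamental discriminants. For indices $tp^2$ with $t$ fixed and $p$ prime, equidistribution follows from the Sato–Tate theorem ([IW]). For fundamental discriminants there is no multiplicative structure to use. Lester and Radziwiłł [LR] obtained a positive proportion of sign changes under the generalized Riemann hypothesis.

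Over function fields the size of the coefficients is well understood. Altuğ and Tsimerman [AT] proved the metaplectic Ramanujan bound over $\mathbf F_q(t)$. Katz [Ka1] computed the monodromy of quadratic twists, which gives the distribution of the central values over a growing field of constants. These results concern only the squares of the coefficients.

We prove the Bruinier–Kohnen statement in the same limit as Katz, for discriminants in a fixed residue class at the bad places. The version with shifts is of the kind proved for the Möbius function in [CR]. We claim nothing about the conjecture over $\mathbf Q$, or about a fixed field of constants with $\deg D\to\infty$.

**0.3. Square roots and spinors.** The central value is $\det(1-\mathrm{Frob})$ on a space with a symmetric bilinear form. The function $\det(1+A)$ on $SO(n)$ is non-negative, but it acquires an analytic square root only on $\mathrm{Spin}(n)$. Hence a square root which is itself a trace function forces the monodromy to pass through the spin group. The kernel of $\mathrm{Spin}(n)\to SO(n)$ then exchanges the two signs.

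The expectation that these square roots should be categorified by spinor modules is not ours. It was formulated by Lysenko in [Ly2], after his geometric version [Ly1] of Waldspurger's formula for unramified covers, and it is part of the general picture of [BZSV]. Our argument needs only an identity of functions. The sheaf-theoretic reading of the Fourier expansion in 1.4 is that of Drinfeld and Laumon ([Dr], [Lau]). The computation of monodromy by moments in 2.4 is the method of Larsen and Katz ([Ka2]).

## 1. Toric periods and central values

**1.1. Cusp forms.** Let $k$ be a finite field of odd order $q$, let $k_m$ be its extension of degree $m$, and put $q_m=q^m$. Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $k$, and $F_m$ the function field of $X\otimes k_m$. Fix a reduced effective divisor $S\subset X$, possibly empty. Fix also a prime $\ell\nmid q$ and an identification $\overline{\mathbf Q}_\ell=\mathbf C$.

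Let $E$ be a geometrically irreducible lisse $\overline{\mathbf Q}_\ell$-sheaf of rank two on $X\setminus S$, with trivial determinant. Denote by $N$ its Artin conductor, a divisor supported in $S$, and by $j_*E$ its direct image on $X$. By the theorems of Drinfeld and Lafforgue (see [Laf]), $E$ is pure of weight zero. Moreover, for every $m$ it corresponds to a cuspidal representation $\pi_m$ of $PGL_2$ over $F_m$, with the same local $L$- and $\varepsilon$-factors. This representation has conductor $N$ and tempered local components.

By a *parabolic bundle* we mean a vector bundle $\mathcal E$ of rank two together with a line subbundle of $\mathcal E|_N$, called the flag. The new vector $f_m\in\pi_m$ is a function on the isomorphism classes of parabolic bundles on $X\otimes k_m$. It is invariant under tensoring by line bundles.

**1.1.1. Fourier expansion.** Call an exact sequence of bundles
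$$0\to\mathcal A\to\mathcal E\to\mathcal B\to 0$$
*adapted* if $\mathcal A|_N$ is the flag. Adapted sequences exist over any field of constants: lift a generator of the flag to a rational section of $\mathcal E$, and saturate.

For an effective divisor $Z$ on $X\otimes k_m$, let $\lambda_m(Z)$ be the corresponding coefficient of the Dirichlet series $L(s,\pi_m)$. Fix a non-trivial character $\psi$ of $k$, and put $\psi_m=\psi\circ\mathrm{Tr}_{k_m/k}$. We normalize $f_m$ by its Whittaker expansion. For an adapted sequence with class $e\in H^1(\mathcal A\mathcal B^{-1})$, this expansion reads
$$f_m(\mathcal E)=\sum_{0\ne\alpha\in H^0(\omega_X\mathcal B\mathcal A^{-1})}q_m^{-\frac12\deg\operatorname{div}\alpha}\,\lambda_m(\operatorname{div}\alpha)\,\psi_m(\langle e,\alpha\rangle).\tag{1.1}$$
The $\lambda_m(Z)$ are real, because $\pi_m$ is unitary and self-dual. The substitution $\alpha\mapsto-\alpha$ shows that $f_m$ is real.

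**1.2. Discriminants.** Fix a line bundle $\mathcal L$ on $X$ such that
$$d:=2\deg\mathcal L\ \ge\ 2g+\deg S+7.\tag{1.2}$$
Let $W$ be $H^0(\mathcal L^2(-S))$, regarded as an affine space over $k$. By Riemann–Roch, $W$ maps onto the sections of $\mathcal L^2$ over any subscheme of $X\setminus S$ of length at most eight.

**1.2.1. Definition.** *A family is a quadruple $(E,\delta,h,s)$ consisting of:*

*(i) a sheaf $E$ as in 1.1;*

*(ii) a non-zero section $\delta$ of the square of a line bundle $\mathcal L_0$, with simple zeros;*

*(iii) a section $h$ of $\mathcal L^2$;*

*(iv) a nowhere vanishing section $s$ of $\mathcal L\mathcal L_0|_S$ with $s^2=\delta h|_S$.*

The simplest choice is $\mathcal L_0=\mathcal O$, $\delta=1$. In general $\delta$ plays the role of Kohnen's auxiliary discriminant.

The discriminants of the family are the sections $D=h+w$, $w\in W$. Let $U\subset W$ be the open set where $\delta D$ has simple zeros. It is non-empty, since a double zero of $D$ at a given point is a condition of codimension two. Denote by $\chi_D$ and $\chi_\delta$ the idele class characters defined by $\sqrt D$ and $\sqrt\delta$.

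**1.2.2. Periods.** For $w\in U(k_m)$, let $\nu:Y\to X\otimes k_m$ be the smooth ramified double cover $y^2=\delta D$. Its genus $g_Y$ does not depend on $w$.

The section $s$ singles out one of the two sheets over $S$. Hence for a line bundle $M$ on $Y$, the restriction $\nu_*M|_N$ is an ordered sum of two line bundles. We take the first as the flag.

Adjoining $\sqrt\delta$ gives an étale double cover of $Y$, possibly split. Its character $\chi=\chi_\delta\circ\mathrm{Nm}$ is the *genus character* of $\operatorname{Pic}Y$. It is trivial on line bundles coming from $X$. Put
$$P_m(w)=\sum_{M\in\operatorname{Pic}Y/\nu^*\operatorname{Pic}X}\chi(M)\,f_m(\nu_*M).\tag{1.3}$$
Here and below, Picard groups are taken over $k_m$. The sum is finite and real.

**1.3. Proposition.** *There are constants $\kappa_m>0$ such that for all $w\in U(k_m)$*
$$P_m(w)^2=\kappa_m\,L(\tfrac12,\pi_m\otimes\chi_\delta)\,L(\tfrac12,\pi_m\otimes\chi_D).\tag{1.4}$$
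*The two $L$-functions on the right have the same root number.*

**Proof.** Write $F,\pi,f$ for $F_m,\pi_m,f_m$. Let $F'$ be the function field of $Y$ and $\eta$ its quadratic character. Let $\mathbf T\subset PGL_2$ be the torus $F'^*/F^*$, embedded by a choice of basis of $F'$.

We use Waldspurger's formula, proved for function fields in [CW]. Take $\varphi=\otimes\varphi_v\in\pi$ and a Haar measure $dt=\prod dt_v$ on $\mathbf T(\mathbf A)$. Put $[\mathbf T]=\mathbf T(F)\backslash\mathbf T(\mathbf A)$. The formula says that
$$\Big|\int_{[\mathbf T]}\varphi\chi\,dt\Big|^2=c(\pi)\,\langle\varphi,\varphi\rangle\,\frac{\operatorname{vol}[\mathbf T]}{L(1,\eta)}\,L(\tfrac12,\pi_{F'}\otimes\chi)\prod_v\beta_v,\tag{1.5}$$
where $c(\pi)>0$ depends only on $\pi$, and
$$\beta_v=\frac{L_v(1,\eta)\,L_v(1,\operatorname{ad}\pi)}{\zeta_v(2)\,L_v(\frac12,\pi_{F'}\otimes\chi)}\int_{\mathbf T(F_v)}\frac{\langle\pi_v(t)\varphi_v,\varphi_v\rangle}{\langle\varphi_v,\varphi_v\rangle}\,\chi_v(t)\,dt_v .$$

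Let $\varphi$ be the right translate of $f$ by an adelic matrix representing the parabolic bundle $\nu_*\mathcal O_Y$. It has the same norm as $f$, and it is invariant under the integral units of $F'$. At each place, give the image of these units in $\mathbf T(F_v)$ volume one.

The map $\nu^*$ is injective on $\operatorname{Pic}X$, because $\nu_*\mathcal O_Y=\mathcal O\oplus(\mathcal L\mathcal L_0)^{-1}$ and the second summand has negative degree. So an element of $F'^*$ whose divisor comes from $X$ lies in $F^*$. It follows that the integral on the left of (1.5) is exactly $P_m(w)$. For the same reason, and by the class number formula,
$$\operatorname{vol}[\mathbf T]=\frac{2\,\#\operatorname{Pic}^0Y}{\#\operatorname{Pic}^0X}=2\,q_m^{\,g_Y-g}\,L(1,\eta).$$
Moreover $L(s,\pi_{F'}\otimes\chi)=L(s,\pi\otimes\chi_\delta)L(s,\pi\otimes\chi_D)$. To obtain (1.4), it remains to see that $\prod\beta_v$ is positive and independent of $w$. There are three kinds of places.

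(a) If $v\notin S$ is unramified in $F'$, all the local data are unramified, and $\beta_v=1$ by the standard computation of [Wa2].

(b) Let $v$ be ramified in $F'$, so that $v\notin S$. Let $Q$ be the order of its residue field, $a^{\pm1}$ the Satake parameters of $\pi_v$, and $b=\pm1$ the value of $\chi_v$ on a uniformizer of $F'_v$. The group $\mathbf T(F_v)$ consists of two cosets of the units. On the non-trivial coset, the spherical function equals $Q^{1/2}(a+a^{-1})/(Q+1)$. Thus the local integral is
$$1+b\,\frac{Q^{1/2}(a+a^{-1})}{Q+1}=\frac{(1+baQ^{-1/2})(1+ba^{-1}Q^{-1/2})}{1+Q^{-1}}.$$
The factor in front of it is
$$\frac{(1-Q^{-2})(1-baQ^{-1/2})(1-ba^{-1}Q^{-1/2})}{(1-Q^{-1})(1-a^2Q^{-1})(1-a^{-2}Q^{-1})}.$$
Their product is $1$.

(c) A place $v\in S$ splits in $F'$. In a basis given by the two sheets, $\mathbf T(F_v)$ is the diagonal torus, $\varphi_v$ is the new vector, and $\chi_v$ is the unramified character $\chi_{\delta,v}$. None of this depends on $w$. Computing in the Kirillov model, one sees that the local integral is a positive multiple of $|L(\frac12,\pi_v\otimes\chi_{\delta,v})|^2$. Hence $\beta_v>0$.

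Finally, consider the root numbers. For $v\notin S$ we have $\varepsilon(\frac12,\pi_v\otimes\chi_{D,v})=\chi_{D,v}(-1)$. For $v\in S$ the character $\chi_{D,v}$ is unramified, and twisting by it multiplies the local root number by its value on the $v$-part of $N$. The product formula gives
$$\varepsilon(\pi\otimes\chi_D)=\varepsilon(\pi)\,\chi_D(N),\tag{1.6}$$
and similarly for $\delta$. Since $\delta D$ is a square at every point of $S$, we have $\chi_D(N)=\chi_\delta(N)$. ∎

**1.3.1. Normalized coefficients.** Call $m$ *admissible* for the family if $L(\frac12,\pi_m\otimes\chi_\delta)\ne0$. For other $m$ all periods vanish.

Admissibility means that no normalized Frobenius eigenvalue of $L(s,\pi_1\otimes\chi_\delta)$ is an $m$-th root of unity. So if $m=1$ is admissible, then so are all integers prime to a certain fixed number. Such families exist for every $E$, after an extension of $k$: see 2.6.

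Central values are non-negative by the Riemann hypothesis ([De]). For admissible $m$ we put
$$C_m(w)=\big(\kappa_m\,L(\tfrac12,\pi_m\otimes\chi_\delta)\big)^{-1/2}P_m(w).$$
This real number has the sign of the period, and
$$C_m(w)^2=L(\tfrac12,\pi_m\otimes\chi_D),\qquad\varepsilon(\pi_m\otimes\chi_D)=1.\tag{1.7}$$

**1.4. Trace functions.** Let $B$ be a separated scheme of finite type over $k$. By a *trace function* on $B$ we mean a sequence of functions $B(k_m)\to\mathbf C$, $m\ge1$, which is an integral linear combination of the Frobenius traces of mixed constructible sheaves.

Trace functions are stable under products and inverse images, and they can be glued along a stratification. By Grothendieck's trace formula and [De], they are also stable under summation over the fibers of a morphism.

Recall two examples. The function $\psi_m$ on the affine line comes from the Artin–Schreier sheaf. The function $Z\mapsto\lambda_m(Z)$ on $\operatorname{Sym}^aX$ comes from the $S_a$-invariants in the direct image of $(j_*E)^{\boxtimes a}$.

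**1.4.1. Proposition.** *a) For any family $(\mathcal E_b)_{b\in B}$ of parabolic bundles, $b\mapsto f_m(\mathcal E_b)$ is a trace function on $B$.*

*b) There are constants $b_m>0$ such that $b_mP_m$ is a trace function on $U$.*

**Proof.** a) By noetherian induction we may assume that $B$ is integral, and replace it by any dense open subset. Choose an adapted sequence over the function field of $B$. After shrinking, it extends over $B$. After shrinking again, the spaces $H^0(\omega_X\mathcal B_b\mathcal A_b^{-1})$ form a vector bundle whose formation commutes with base change.

Let $B'$ be the complement of its zero section. On $B'$ the pairing $\langle e,\alpha\rangle$ is a regular function, and $\operatorname{div}\alpha$ is a morphism to a fixed symmetric power of $X$. So the summand in (1.1) is a trace function on $B'$. It remains to sum over the fibers of $B'\to B$.

b) The curves $Y$ form a smooth projective family $\mathcal Y\to U$. The genus characters come from an étale double cover of $\mathcal Y$. On the relative symmetric power $\operatorname{Sym}^a(\mathcal Y/U)$, the function $Z\mapsto\chi(Z)$ is the trace function of the symmetric power of the corresponding sheaf of rank one. By a), $Z\mapsto f_m(\nu_*\mathcal O(Z))$ is a trace function as well. Therefore
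$$R_{a,m}(w)=\sum_{Z\in\operatorname{Sym}^aY(k_m)}\chi(Z)\,f_m(\nu_*\mathcal O(Z))$$
is a trace function on $U$.

Take $a>2g_Y-2$. Every class in $\operatorname{Pic}^aY$ contains exactly $p_{a,m}=\#\mathbf P^{a-g_Y}(k_m)$ effective divisors. The set $\operatorname{Pic}^aY\sqcup\operatorname{Pic}^{a+1}Y$ covers the quotient group in (1.3) exactly $\#\operatorname{Pic}^0X$ times. Hence
$$p_{a+1,m}R_{a,m}+p_{a,m}R_{a+1,m}=p_{a,m}\,p_{a+1,m}\,\#\operatorname{Pic}^0X\cdot P_m .$$
The left hand side is a trace function. ∎

## 2. Monodromy and equidistribution

**2.1. The spin character.** Let $\gamma\mapsto\bar\gamma$ be the double covering of compact groups $\mathrm{Spin}(n)\to SO(n)$, $n\ge3$. Let $\Delta_n$ be the spin representation, of dimension $2^{[n/2]}$. For even $n$ it is the sum of the two half-spin representations. Put
$$\sigma_n(\gamma)=2^{\,n/2-[n/2]}\operatorname{tr}(\gamma\,|\,\Delta_n).$$
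On a maximal torus the trace equals $\prod_j2\cos(\theta_j/2)$, where the $\theta_j$ are the rotation angles. Thus $\sigma_n$ is real, and
$$\sigma_n(\gamma)^2=\det(1+\bar\gamma).\tag{2.1}$$
The non-trivial element of the kernel of the covering changes the sign of $\sigma_n$.

Now fix $X,S,\mathcal L$ satisfying (1.2), and consider $r$ families $(E_i,\delta_i,h_i,s_i)$. We call them *distinct* if for all $i\ne j$ either $h_i\ne h_j$, or $E_i$ and $E_j$ are not geometrically isomorphic. From now on $U$ denotes the intersection of their open sets, and objects attached to the $i$-th family carry the index $i$.

For $w\in U(k_m)$ put
$$\Lambda_{i,m}(w;T)=L(\tfrac12+z,\pi_{i,m}\otimes\chi_{h_i+w}),\qquad T=q_m^{-z}.$$
This is a real polynomial in $T$ of degree
$$n_i=4g-4+2d+\deg N_i\ \ge 12.$$
We will compare the following two points of the space $\mathbf R\times\mathbf R[T]_{\le n_i}$:
$$x_{i,m}(w)=\big(C_{i,m}(w),\ \Lambda_{i,m}(w;T)\big),\qquad x_i(\gamma)=\big(\sigma_{n_i}(\gamma),\ \det(1+T\bar\gamma)\big).$$

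**2.2. Theorem.** *Let the $r$ families be distinct, and let $m$ run over the integers admissible for all of them.*

*a) For every polynomial function $\Phi$,*
$$\frac1{\#U(k_m)}\sum_{w\in U(k_m)}\Phi\big(x_{1,m}(w),\dots,x_{r,m}(w)\big)=\int\Phi\big(x_1(\gamma_1),\dots,x_r(\gamma_r)\big)\,d\gamma+O(q^{-m/2}).\tag{2.2}$$
*The integral is taken over $\prod\mathrm{Spin}(n_i)$ with its Haar probability measure. The implied constant depends on $\Phi$ and on the families.*

*b) For every $(e_1,\dots,e_r)\in\{\pm1\}^r$,*
$$\lim_{m\to\infty}\frac{\#\{w\in U(k_m)\ |\ e_iP_{i,m}(w)>0\text{ for all }i\}}{\#U(k_m)}=2^{-r}.$$
*In the limit, the vector of signs is independent of the polynomials $\Lambda_{i,m}(w;T)$.*

The proof is given in 2.5. We first treat the two statements on which it rests.

**2.3. Lemma.** *Let $H$ be a compact connected Lie group, $\rho=(\rho_i):H\to\prod SO(n_i)$ a surjective homomorphism, and $A_i\in SO(n_i)$. Let $c_i:H\to\mathbf C$ be real-analytic functions with*
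$$c_i(u)^2=\det(1+A_i\rho_i(u)).$$
*Then there are a surjective homomorphism $\tilde\rho:H\to\prod\mathrm{Spin}(n_i)$ lifting $\rho$, and lifts $\tilde A_i$ of the $A_i$, such that*
$$c_i(u)=\sigma_{n_i}(\tilde A_i\tilde\rho_i(u)).$$

**Proof.** Fix $i$, and consider the double covering
$$H'=\{(u,\gamma)\in H\times\mathrm{Spin}(n_i)\ |\ \bar\gamma=A_i\rho_i(u)\}\to H.$$
By (2.1), on $H'$ we have
$$\big(c_i(u)-\sigma_{n_i}(\gamma)\big)\big(c_i(u)+\sigma_{n_i}(\gamma)\big)=0.$$
Both factors are analytic, so on each connected component one of them vanishes identically.

The covering involution preserves $c_i$ and changes the sign of $\sigma_{n_i}$. Neither function is identically zero, because $\rho_i$ is surjective. Hence $H'$ has two components, and $c_i=\sigma_{n_i}$ on one of them.

That component is the graph of a continuous map $\gamma_i:H\to\mathrm{Spin}(n_i)$. Put $\tilde A_i=\gamma_i(1)$ and $\tilde\rho_i=\tilde A_i^{-1}\gamma_i$. Then $\tilde\rho_i$ is a continuous lift of $\rho_i$ preserving the identity. Since $H$ is connected, it is a homomorphism. The image of $\tilde\rho$ has full dimension in the connected group $\prod\mathrm{Spin}(n_i)$, so $\tilde\rho$ is surjective. ∎

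**2.4. Orthogonal monodromy.** On $X\times U$ consider the tensor product of $j_*E_i$ with the quadratic Kummer sheaf of $h_i+w$, extended by zero along the divisor of $h_i+w$. This divisor is étale over $U$ and disjoint from $S\times U$, and the ramification along it is tame. So the sheaf is locally acyclic over $U$.

Its first higher direct image on $U$ is therefore lisse. The other direct images vanish, since $E_i$ is geometrically irreducible. Denote by $V_i$ the twist of the first direct image which multiplies Frobenius over $k_m$ by $q_m^{-1/2}$.

The sheaf $V_i$ has rank $n_i$, by the Grothendieck–Ogg–Shafarevich formula. It is pure of weight zero ([De], 3.2.3). The alternating form on $E_i$ gives, by Poincaré duality, a non-degenerate symmetric form on $V_i$. We have
$$\Lambda_{i,m}(w;T)=\det(1-T\,\mathrm{Frob}_w\,|\,V_i),\tag{2.3}$$
and the root number of this $L$-function is $\det(-\mathrm{Frob}_w\,|\,V_i)$.

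**2.4.1. Proposition.** *For distinct families, the geometric monodromy group of $\bigoplus V_i$ contains $\prod SO(V_i)$.*

**Proof.** Call this group $G$. By purity its identity component is semisimple ([De], 1.3.9 and 3.4.1).

Let $\tau_m$ be the quadratic character of $k_m$, extended by zero. It makes sense on the fibers of $\mathcal L^2$. Let $a_i(x)$ be the trace of Frobenius on $E_i$ at $x$; it lies in $[-2,2]$. For $w\in W(k_m)$ put
$$t_i(w)=-q_m^{-1/2}\sum_{x\in(X\setminus S)(k_m)}a_i(x)\,\tau_m\big(h_i(x)+w(x)\big).$$
On $U(k_m)$ this differs from $\operatorname{tr}(\mathrm{Frob}_w|V_i)$ by $O(q_m^{-1/2})$, the contribution of $S$.

Choose $w$ uniformly in $W(k_m)$. For each $x$, the $r$ summands form a bounded random vector of mean zero. By 1.2, any eight of these vectors are independent.

We claim that the covariance matrix of $(t_1,\dots,t_r)$ tends to the identity. Suppose first that $h_i\ne h_j$. For all but at most $d$ points $x$ we have $h_i(x)\ne h_j(x)$, and then the mean of the product of the two values of $\tau_m$ is $-1/q_m$. So the covariance is $O(1/q_m)$. If $h_i=h_j$, the covariance is
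$$(1-q_m^{-1})\,q_m^{-1}\sum_xa_i(x)a_j(x).$$
By [De] this tends to $1$ for $i=j$, and to $0$ for geometrically non-isomorphic sheaves. This proves the claim.

Now expand a mixed moment of order at most eight. Terms in which some point $x$ occurs exactly once have mean zero. Among the remaining terms, those in which some point occurs three or more times contribute $O(q_m^{-1/2})$. Thus these moments tend to the moments of independent standard Gaussian variables. In particular the mean of $t_i^8$ tends to $105$, and for $i\ne j$ the mean of $t_i^2t_j^2$ tends to $1$. Both functions are non-negative, and the density of $U(k_m)$ in $W(k_m)$ tends to one. So the upper limits of their means over $U(k_m)$ are at most $105$ and $1$.

For a lisse sheaf on $U$ which is pure of weight zero, the mean trace over $U(k_m)$ equals the trace of $\mathrm{Frob}^m$ on the geometric coinvariants, up to $O(q_m^{-1/2})$. The eigenvalues on the coinvariants lie on the unit circle. Hence along a suitable sequence of $m$ this trace tends to their dimension. We conclude that
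$$\dim(V_i^{\otimes8})^G\le105,\qquad\dim(V_i^{\otimes2}\otimes V_j^{\otimes2})^G\le1\quad(i\ne j).\tag{2.4}$$

We apply the following theorem of Guralnick and Tiep ([GT], Theorem 1.4). Let $\dim V\ge5$. If a closed subgroup of $O(V)$ with reductive identity component has no more invariants in $V^{\otimes8}$ than $O(V)$, which has $105$, then it contains $SO(V)$. Thus $\operatorname{Lie}G$ maps onto each of the simple Lie algebras $\mathfrak{so}(V_i)$.

Suppose that $\operatorname{Lie}G$ is smaller than their direct sum. Since it is semisimple, two of the projections, say the $i$-th and the $j$-th, then have the same kernel. This gives a $G$-equivariant isomorphism $\Lambda^2V_i\cong\Lambda^2V_j$. Together with the product of the two quadratic forms, it yields two independent invariants in $V_i^{\otimes2}\otimes V_j^{\otimes2}$. This contradicts (2.4). ∎

**2.5. Proof of Theorem 2.2.** All points $x_{i,m}(w)$ lie in a fixed compact set, by (1.7) and purity. So replacing $U$ by a dense open subset changes the left side of (2.2) only by $O(q^{-m})$. It is also enough to treat large $m$.

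*Step 1: a group carrying the periods.* By Proposition 1.4.1, after shrinking $U$ each $b_{i,m}P_{i,m}$ is an integral combination of traces of irreducible pure lisse sheaves. Each such sheaf is a constant twist of a sheaf whose determinant has finite order ([De], 1.3.4), and the latter has weight zero. We obtain finitely many sheaves $\mathcal F_a$ of this kind with the following property: for each $i$ and each admissible $m$, the function $C_{i,m}$ is a linear combination of the traces of the $\mathcal F_a$, with coefficients depending on $i$ and $m$ only.

Let $\Gamma$ and $G$ be the arithmetic and geometric monodromy groups of $\bigoplus\mathcal F_a\oplus\bigoplus V_i$. The group $G^0$ is semisimple. The quotient $\Gamma/G$ is finite cyclic, because all summands are irreducible and have determinants of finite order ([De], 1.3.9–1.3.12).

Choose a maximal compact subgroup $K\subset\Gamma(\mathbf C)$. Let $K_m$ be its intersection with the coset of $G$ containing the Frobenius elements over $k_m$. There are only finitely many different sets $K_m$. By purity, the semisimple part of $\mathrm{Frob}_w$, $w\in U(k_m)$, is conjugate to an element $\vartheta_w\in K_m$.

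Let $\phi$ be a finite linear combination of characters of $K$. Then
$$\frac1{\#U(k_m)}\sum_w\phi(\vartheta_w)=\int_{K_m}\phi+O_\phi(q^{-m/2}),\tag{2.5}$$
where $K_m$ has its invariant probability measure. This is Deligne's equidistribution theorem. Indeed, consider the character of an irreducible representation. If the representation is trivial on $G$, the character is constant on $K_m$. Otherwise it has no $G$-invariants. Then the integral vanishes, and the estimate follows from the trace formula and [De], 3.3.1.

Choose bases in the $V_i$ so that $K$ acts by homomorphisms $\rho_i:K\to O(n_i)$ to the compact orthogonal groups. By Proposition 2.4.1, $K^0$ maps onto $\prod SO(n_i)$.

*Step 2: from Frobenius classes to the whole coset.* Let $c_{i,m}$ be the combination of the characters of the $\mathcal F_a$ found in Step 1, so that $c_{i,m}(\vartheta_w)=C_{i,m}(w)$. By (1.7) and (2.3), the two functions
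$$c_{i,m}^2-\det(1-\rho_i),\qquad\det(-\rho_i)-1\tag{2.6}$$
vanish at all $\vartheta_w$, $w\in U(k_m)$. They belong to a finite-dimensional space $\mathcal H$ spanned by characters, and $\mathcal H$ does not depend on $m$.

Choose an orthonormal basis $(\phi_b)$ of the space of restrictions of $\mathcal H$ to $K_m$, and apply (2.5) to the products $\phi_b\bar\phi_{b'}$. It shows that the Hermitian form
$$\phi\mapsto\frac1{\#U(k_m)}\sum_w|\phi(\vartheta_w)|^2$$
on this space is positive definite for all large $m$. Consequently, for large admissible $m$, the functions (2.6) vanish *identically on $K_m$*.

*Step 3: passage to the spin group.* Let $u_0K^0$ be a connected component of $K_m$. By Step 2, the element $A_i=-\rho_i(u_0)$ lies in $SO(n_i)$, and
$$c_{i,m}(u_0u)^2=\det(1+A_i\rho_i(u)),\qquad u\in K^0.$$
Apply Lemma 2.3 with $H=K^0$. It gives
$$\big(c_{i,m}(u_0u),\ \det(1-T\rho_i(u_0u))\big)=x_i\big(\tilde A_i\tilde\rho_i(u)\big).\tag{2.7}$$
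The map $u\mapsto(\tilde A_i\tilde\rho_i(u))_i$ is a translate of a surjective homomorphism. So it carries the Haar measure of $K^0$ to that of $\prod\mathrm{Spin}(n_i)$.

Let $\phi_m$ be the function obtained by substituting the pairs $(c_{i,m},\det(1-T\rho_i))$ into $\Phi$. It is a finite combination of characters. By (2.7), its mean over every component of $K_m$ equals the integral in (2.2).

It remains to control the dependence on $m$. On each component, $c_{i,m}$ is one of the two analytic square roots of a fixed function. Hence only finitely many pairs $(K_m,\phi_m|_{K_m})$ occur. Applying (2.5) to this finite list proves a).

*Step 4: signs.* By a) and the Weierstrass theorem, the distributions of $(x_{i,m}(w))_i$ converge weakly to that of $(x_i(\gamma_i))_i$. The zero set of the analytic function $\sigma_{n_i}$ has measure zero, so signs may be used in test functions.

The kernel of $\prod\mathrm{Spin}(n_i)\to\prod SO(n_i)$ preserves Haar measure and all polynomials $\det(1+T\bar\gamma_i)$. It permutes the $2^r$ patterns of signs of the $\sigma_{n_i}(\gamma_i)$ simply transitively. This proves b). ∎

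**2.6. Remark.** After a finite extension of $k$, every sheaf $E$ as in 1.1 belongs to a family with infinitely many admissible $m$.

To see this, note that the sheaf $V$ of 2.4 and the proof of Proposition 2.4.1 involve only $E$ and a section $h$ without zeros on $S$. We may assume that the points of $S$ are rational. If $\deg N$ is even, then $n$ is even, and $\det(1-A)$ is not identically zero on $SO(n)$. If $\deg N$ is odd, then by (1.6) we can make the root number $1$, for infinitely many odd $m$, by choosing the value of $h$ at a point of odd multiplicity. In both cases (2.5), applied to $V$ alone, provides a section $\delta=h+w$ over some $k_m$ with non-zero central value. Over this field we may take $\mathcal L_0=\mathcal L$ and $s=h|_S$.

## Appendix. Periods as Fourier coefficients

We recall the link between (1.3) and theta series in the simplest case $S=\emptyset$, $\delta=1$, $m=1$.

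For a bundle $\mathcal E$ of rank two, let $\mathcal End_0\,\mathcal E$ be the bundle of its endomorphisms of trace zero. The square of such an endomorphism is a scalar, and this defines a ternary quadratic form. For a line bundle $\mathcal L$ and a class $u\in H^1(\omega_X\mathcal L^{-2})$ put
$$\theta(\mathcal E;\mathcal L,u)=\sum_{\xi\in H^0(\mathcal End_0\,\mathcal E\otimes\mathcal L)}\psi(\langle u,\xi^2\rangle).$$
Up to a factor depending on $\mathcal L$, this is the theta kernel for $PGL_2=SO_3$ and the metaplectic cover of $SL_2$. The pair $(\mathcal L,u)$ plays the role of a point of the upper half-plane, with $u$ as its real part.

The form of half-integral weight attached to $f_1$ is
$$\sum_{\mathcal E}\frac{f_1(\mathcal E)\,\theta(\mathcal E;\mathcal L,u)}{\#\operatorname{Aut}\mathbf P(\mathcal E)}=\sum_{D\in H^0(\mathcal L^2)}c(\mathcal L,D)\,\psi(\langle u,D\rangle),$$
where $\mathcal E$ is taken modulo tensoring by line bundles. So $c(\mathcal L,D)$ is the weighted sum of $f_1$ over pairs $(\mathcal E,\xi)$ with $\xi^2=D$. If $D$ has simple zeros, such a pair is the same as a line bundle on the curve $y^2=D$. When this cover is ramified, the pair has no non-trivial projective automorphisms. Thus $c(\mathcal L,D)$ is the period (1.3). A level, or a genus character, corresponds to another choice of test function in the theta kernel, as in [Ko].

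*Example.* Let $X=\mathbf P^1$, let $S$ consist of $\infty$ and the zeros of a square-free polynomial $R$, and let $\delta=1$. Let $E$ be the first cohomology, normalized to weight zero, of an elliptic curve over $k(t)$ with non-constant $j$-invariant and good reduction outside $S$. Assume that its $L$-function does not vanish at the central point.

As discriminants take the monic square-free polynomials $D\equiv1\bmod R$ of a fixed even degree $d\ge\deg R+8$. The periods are then the analogues of Shintani's sums of cycle integrals for real quadratic fields. Theorem 2.2 says that, as the field of constants grows through admissible degrees, half of them are positive and half are negative. Likewise, each of the four pairs of signs at $D$ and $D+R$ has frequency $1/4$.
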